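\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{result}{Theorem}
\renewcommand{\theresult}{\Alph{result}}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}

\newcommand{\di}{\mathrm{d}}
\newcommand{\Bm}{\mathfrak{B}}
\newcommand{\id}{\mathrm{id}}
\let\ge=\geqslant
\let\le=\leqslant

\begin{document}
\title[Bernstein functions and the critical mass]{Evolution families of Bernstein functions and the critical mass for coagulation with fragmentation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
When particles merge according to the multiplicative kernel and break up at a rate proportional to their size, the two mechanisms scale in the same way. A conjecture going back to Vigil and Ziff predicts that, for uniform binary breakup, a critical value of the total mass separates global existence from gelation. We prove this conjecture and determine the critical mass for every self-similar breakup law: if $N$ is the mean number of fragments, then a global mass-conserving solution exists if and only if the mass is at most $2(N-1)$. For finite $N$ we construct self-similar solutions of every subcritical mass. Under a monotonicity condition, satisfied by uniform and power-law breakup, they attract all solutions. The characteristics of the transformed equation form an evolution family of Bernstein functions.
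\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Coagulation--fragmentation equations describe the size distribution in a system of particles that merge and break up; see~\cite{BLL} for a general account. Each such event preserves mass. Nevertheless, if large particles merge fast enough, some of the mass reaches infinite size in finite time. This is called \textsl{gelation}. For homogeneous rates, comparing the degrees of homogeneity tells whether gelation occurs~\cite{EMP,ELMP}, except when the two mechanisms are balanced. In that case the outcome is expected to depend on the total mass.

The basic balanced model has coagulation kernel $xy$ and constant fragmentation kernel:
\begin{multline}\label{EQ_VZ}
\partial_tc_t(x)=\frac12\int_0^x y(x-y)c_t(y)c_t(x-y)\,\di y-xc_t(x)\int_0^\infty yc_t(y)\,\di y\\
-\frac x2\,c_t(x)+\int_x^\infty c_t(y)\,\di y.
\end{multline}
As long as the mass $m=\int xc_t(x)\,\di x$ is conserved, the number of particles changes at the constant rate $m(1-m)/2$. This rules out global mass conservation for $m>1$. The conjecture that there is a global mass-conserving solution whenever $m\le1$ goes back to Vigil and Ziff~\cite{VZ}; see also~\cite{Piskunov} and the discussion in~\cite{TV}.

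Lauren\c{c}ot~\cite{L1} proved global existence for small mass in a family of balanced models with power-law breakup. For~\eqref{EQ_VZ} his condition reads $m<1/(4\log2)$. He also constructed self-similar solutions of small mass~\cite{L2}. Tran and Van~\cite{TV} transformed~\eqref{EQ_VZ} into a singular Hamilton--Jacobi equation and obtained global existence for $m<1/2$ under moment assumptions, uniqueness for $m\le 1$, and non-existence for $m>1$. The large-time behaviour of that Hamilton--Jacobi equation at $m=1$ is studied in~\cite{MTV}, and short-time existence for any mass in~\cite{TV2}. To our knowledge, existence in the range $1/2\le m\le1$ has remained open, and the critical mass has not been determined for any other breakup law.

Our construction of local solutions adapts a technique from the work of Gumenyuk, Hasebe and P\'erez~\cite{GHP}. They treat Bernstein functions as a closed semigroup of self-maps of a half-plane. They show that a non-autonomous flow stays in this semigroup when its vector field stays in the cone of generators, and, by means of Euler products, that this cone contains $-f$ for every Bernstein function~$f$. Bernstein transforms are a familiar tool for coagulation equations~\cite{MP,DLP,TV}. What links the two subjects is that the transform $g$ of the mass distribution is transported by the vector field $-(1+g)$, which belongs to the cone. Hence solutions can be built by composing Bernstein functions, and no estimates on derivatives of high order are needed to recover a positive measure. Moreover, the flow carries information on the loss of mass backwards in time.

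The purpose of this paper is to prove the conjecture for an arbitrary self-similar breakup law, and to describe the subcritical solutions for large times.

\subsection{Organization of the paper and summary of main results}
Section~\ref{S_prelim} recalls the facts on Bernstein functions that we need and introduces the equation. We normalize it so that a particle of size $x$ breaks at rate~$x$, into $N\in(1,\infty]$ fragments on average.

The results are proved in Section~\ref{S_results}. In Section~\ref{SS_EF} we attach an evolution family to each solution. In Section~\ref{SS_local} we construct local solutions for all data of finite mass (Theorem~\ref{TH_local}).

The main result is Theorem~\ref{TH_main} in Section~\ref{SS_critical}: \textit{a global mass-conserving solution exists if and only if $m\le 2(N-1)$}. The critical value is included, and no moment other than the mass is assumed finite. In particular, all binary breakup laws have the same critical mass, and for $N=\infty$ every mass is subcritical. The conjecture for~\eqref{EQ_VZ} is Corollary~\ref{CR_VZ}. The proof combines a regularity estimate for small tails with a lower bound on the mass that must concentrate at a singular time. This strategy is familiar from the Keller--Segel system~\cite{SS}.

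Theorem~\ref{TH_profiles} in Section~\ref{SS_profiles} states that, for $N<\infty$, self-similar solutions exist exactly for the subcritical masses, and stationary ones exactly for the critical mass. Theorem~\ref{TH_conv} in Section~\ref{SS_conv} gives convergence to self-similarity for a class of breakup laws that contains the one in~\eqref{EQ_VZ}.

Outside this class we do not prove convergence, and we prove uniqueness only for data with finite second moment. Coagulation kernels other than $xy$ are not considered.

\section{Preliminaries}\label{S_prelim}
\subsection{Bernstein functions and evolution families}
A smooth function $h$ on $(0,\infty)$ is \textsl{completely monotone} if $(-1)^nh^{(n)}\ge0$ for all $n\ge0$. A \textsl{Bernstein function} is a non-negative function with completely monotone derivative. Such a function is non-decreasing and concave, hence subadditive. For $m>0$, let $\Bm_m$ be the set of Bernstein functions $g$ with $g(0^+)=0$ and $g(\infty)=m$. The following facts can be found in \cite[Chapters~1 and~3]{SSV}.

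\begin{result}\label{TH_BF}
\begin{itemize}
\item[\rm(A)] Bernstein functions form a convex cone closed under composition and pointwise limits. Pointwise convergence implies locally uniform convergence of the derivatives on $(0,\infty)$.
\item[\rm(B)] Completely monotone functions form a convex cone closed under products and pointwise limits. If $h$ is completely monotone and $f\not\equiv0$ is a Bernstein function, then $h\circ f$ is completely monotone.
\item[\rm(C)] The formula $g(z)=\int(1-e^{-zx})\,\mu(\di x)$ is a bijection between $\Bm_m$ and the measures $\mu$ of total mass $m$ on $(0,\infty)$. It turns pointwise convergence into weak convergence, and $g'(0^+)=\int x\,\mu(\di x)$.
\end{itemize}
\end{result}

Both cones are also closed under convergent integrals with respect to a parameter. The next statement is a special case of \cite[Theorem~2]{GHP}, combined with the fact that $-f$ is a Bernstein generator for each Bernstein function~$f$ \cite[Section~3.3]{GHP}.

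\begin{result}\label{TH_GHP}
Let $f(\cdot,t)$, $t\in[0,T)$, be Bernstein functions, uniformly bounded and continuous in~$t$. For $z>0$, let $s\mapsto v_{s,t}(z)$, $0\le s\le t$, solve
\[
\frac{\di v}{\di s}=-f(v,s),\qquad v(t)=z.
\]
Then $(v_{s,t})$ is a reverse evolution family of Bernstein functions: each $v_{s,t}$ is a Bernstein function, $v_{t,t}=\id$, and $v_{s,u}=v_{s,t}\circ v_{t,u}$ for $s\le t\le u$.
\end{result}

\subsection{The coagulation--fragmentation equation}
A \textsl{breakup law} is a Borel measure $B$ on $(0,1)$ such that $P(\di\theta):=\theta B(\di\theta)$ is a probability measure. It gives the mean number of fragments of relative size~$\theta$. We fix such a law and put
\[
N:=B\big((0,1)\big)\in(1,\infty],\qquad m_*:=2(N-1),\qquad \kappa:=\int(1-\theta)\,P(\di\theta)\in(0,1).
\]

\begin{definition}\label{DF_sol}
A \textsl{mass-conserving solution} of mass $m\in(0,\infty)$ on $[0,T)$ is a measurable family $(c_t)$ of measures on $(0,\infty)$ such that $\int x\,c_t(\di x)=m$ for all~$t$ and
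\begin{multline}\label{EQ_weak}
\int\varphi\,\di c_t-\int\varphi\,\di c_0=
\int_0^t\bigg[\frac12\iint\big(\varphi(x+y)-\varphi(x)-\varphi(y)\big)\,xy\,c_r(\di x)c_r(\di y)\\
+\int\Big(\int\varphi(\theta x)\,B(\di\theta)-\varphi(x)\Big)\,x\,c_r(\di x)\bigg]\di r
\end{multline}
for all $t\in[0,T)$ and $\varphi\in C_c\big((0,\infty)\big)$, with absolutely convergent integrals. The last requirement is automatic if $N<\infty$.
\end{definition}

From now on, ``solution'' means mass-conserving solution.

\begin{remark}\label{RM_scaling}
If the breakup rate is $ax$ instead of~$x$, then $t\mapsto a^{-1}c_{t/a}$ satisfies~\eqref{EQ_weak}. Equation~\eqref{EQ_VZ} corresponds to $a=1/2$ and $B(\di\theta)=2\,\di\theta$, so that $N=2$. For the power laws $B(\di\theta)=(\nu+2)\theta^\nu\di\theta$ we have $m_*=2/(\nu+1)$ if $\nu>-1$, and $m_*=\infty$ if $-2<\nu\le-1$.
\end{remark}

We write $\mu_t(\di x):=x\,c_t(\di x)$, $M_k(t):=\int x^k c_t(\di x)$, $\lambda:=1+m$, and
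\[
g(z,t):=\int(1-e^{-zx})\,\mu_t(\di x),\qquad U(z,t):=\int_0^zg(\zeta,t)\,\di\zeta.
\]
Primes denote derivatives in~$z$. Thus $g(\cdot,t)\in\Bm_m$ and $g'(0^+,t)=M_2(t)$. By~\eqref{EQ_weak}, $t\mapsto\mu_t$ is vaguely continuous. As the mass is constant, it is weakly continuous, and so $g$ is continuous on $[0,\infty)\times[0,T)$.

\begin{lemma}\label{LM_transform}
For a solution, \eqref{EQ_weak} holds for every continuous $\varphi$ such that $|\varphi(x)|\le C\min\{x,1\}$. A family $g(\cdot,t)\in\Bm_m$, continuous in~$t$, corresponds to a solution if and only if
\begin{equation}\label{EQ_U}
U(z,t)-U(z,s)=\int_s^t\Big[\frac{g(z,r)^2}2+g(z,r)-\int g(\theta z,r)\,B(\di\theta)\Big]\di r
\end{equation}
for all $z>0$ and $0\le s\le t<T$.
\end{lemma}
\begin{proof}
We may suppose that $\varphi\ge0$. Take $0\le\varphi_n\uparrow\varphi$ with compact supports. The term containing $B$ converges by monotone convergence, and all other terms converge to finite limits by dominated convergence. This proves the first assertion.

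For $\varphi(x)=1-e^{-zx}$ we have $\int\varphi\,\di c_t=mz-U(z,t)$ and $\varphi(x+y)-\varphi(x)-\varphi(y)=-\varphi(x)\varphi(y)$. So \eqref{EQ_weak} becomes~\eqref{EQ_U}. Conversely, let $\varphi\in C_c\big((0,\infty)\big)$ and $\varepsilon>0$. By the Weierstrass theorem there is a polynomial $q$ with
\[
|\varphi(x)-(1-e^{-x})q(e^{-x})|\le\varepsilon(1-e^{-x}),\qquad x>0.
\]
Since $(1-e^{-x})q(e^{-x})$ is a linear combination of the functions $1-e^{-kx}$, \eqref{EQ_U} implies~\eqref{EQ_weak}.
\end{proof}

\begin{remark}\label{RM_mass}
Suppose that Bernstein functions $g(\cdot,r)\le\min\{m,Az\}$, $r\in[s,t]$, satisfy~\eqref{EQ_U}. Then $g(\infty,t)=g(\infty,s)$. Indeed, $\int\min\{m,A\theta z\}\,B(\di\theta)$ is finite and is $o(z)$ as $z\to\infty$, by dominated convergence, while $U(z,r)/z\to g(\infty,r)$.
\end{remark}

\section{Results}\label{S_results}
\subsection{The evolution family of a solution}\label{SS_EF}
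We first show that every solution has a finite second moment at positive times.

\begin{lemma}\label{LM_reg}
Let $(c_t)$ be a solution on $[0,T)$ and $L>0$. Suppose that $g(1/L,t)\le\kappa/8$ for all $t\in[a,b)\subset[0,T)$. Then
\begin{equation}\label{EQ_reg}
M_2(t)\le 2Lm\sqrt{m/\kappa}+\min\Big\{M_2(a),\,\frac{2m}{\kappa(t-a)}\Big\},\qquad a<t<b.
\end{equation}
In particular, for every solution, $M_2$ is locally bounded on $(0,T)$. If $M_2(0)<\infty$, it is locally bounded on $[0,T)$.
\end{lemma}
\begin{proof}
For $R>0$ put $\psi(x):=Rx/(R+x)$, $Y(t):=\int\psi\,\di\mu_t$ and $Q(t):=\int\psi^2\,\di\mu_t$. The function $\varphi(x)=x$ satisfies~\eqref{EQ_weak} trivially, and $x\psi(x)=Rx-R^2x/(R+x)$. So by Lemma~\ref{LM_transform} we may use $\varphi(x)=x\psi(x)$. After symmetrization this gives, for a.e.~$t$,
\begin{multline*}
\frac{\di Y}{\di t}=\iint x\big(\psi(x+y)-\psi(x)\big)\,\mu_t(\di x)\mu_t(\di y)\\
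-\iint x\big(\psi(x)-\psi(\theta x)\big)\,P(\di\theta)\mu_t(\di x).
\end{multline*}
The integrands satisfy
\begin{align*}
x\big(\psi(x+y)-\psi(x)\big)&=\frac{R^2xy}{(R+x)(R+x+y)}\le\psi(x)\psi(y),\\
x\big(\psi(x)-\psi(\theta x)\big)&=\frac{(1-\theta)R^2x^2}{(R+x)(R+\theta x)}\ge(1-\theta)\psi(x)^2.
\end{align*}
Hence $\di Y/\di t\le Y^2-\kappa Q$.

On $[a,b)$ we have $\mu_t\big((L,\infty)\big)\le2g(1/L,t)\le\kappa/4$. By the Cauchy--Schwarz inequality, $Y\le Lm+\sqrt{\kappa Q/4}$ and $Y^2\le mQ$. Therefore
\[
\frac{\di Y}{\di t}\le2L^2m^2-\frac\kappa2\,Q\le-\frac\kappa{2m}\,(Y^2-Y_0^2),\qquad Y_0:=2Lm\sqrt{m/\kappa}.
\]
Thus $y:=\max\{Y-Y_0,0\}$ satisfies $\di y/\di t\le-\kappa y^2/(2m)$, with $y(a)\le M_2(a)$. Integrating and letting $R\to\infty$, we get~\eqref{EQ_reg}. Finally, $g$ is continuous and $g(0,t)=0$, so the hypothesis holds on any $[0,b)$ with $b<T$ if $L$ is large.
\end{proof}

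By the lemma, \eqref{EQ_U} can be differentiated. Every solution is such that $g$ is of class $C^1$ on $(0,\infty)\times(0,T)$ and
\begin{equation}\label{EQ_g}
\partial_tg=(1+g)\,g'-\int g'(\theta z,t)\,P(\di\theta).
\end{equation}
Both terms on the right lie in $[0,\lambda M_2(t)]$, so $|\partial_tg|\le\lambda M_2(t)$. Theorem~\ref{TH_GHP} with $f:=1+g$ shows that the characteristics of the first term form a reverse evolution family $(v_{s,t})$ of Bernstein functions. Clearly,
\begin{equation}\label{EQ_v}
z\le v_{s,t}(z)\le z+\lambda(t-s).
\end{equation}

\begin{proposition}\label{PR_EF}
For any solution and $0<s\le t<T$, the function
\[
E(z):=g\big(v_{s,t}(z),s\big)-g(z,t)
\]
is completely monotone. Consequently, for $0\le s\le t<T$ and $z>0$,
\begin{align}
g(z,t)&\le g\big(z+\lambda(t-s),s\big),\label{EQ_transport}\\
|g(z,t)-g(z,s)|&\le g\big(\lambda(t-s),s\big).\label{EQ_modulus}
\end{align}
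\end{proposition}
\begin{proof}
Differentiating $r\mapsto g(v_{r,t}(z),r)$ and using~\eqref{EQ_g}, we find
\[
E(z)=\int_s^t\!\!\int g'\big(\theta v_{r,t}(z),r\big)\,P(\di\theta)\,\di r.
\]
The integrand is completely monotone in~$z$ by Theorem~\ref{TH_BF}\,(B). Hence so is~$E$, and by~\eqref{EQ_v},
\[
0\le E(z)\le E(0^+)\le g\big(\lambda(t-s),s\big).
\]
The left inequality and \eqref{EQ_v} give~\eqref{EQ_transport}, which by subadditivity gives the upper bound for $g(z,t)-g(z,s)$ in~\eqref{EQ_modulus}. The right inequality and $v_{s,t}(z)\ge z$ give the lower bound. The case $s=0$ follows by continuity.
\end{proof}

\subsection{Construction of solutions}\label{SS_local}
\begin{theorem}\label{TH_local}
Let $c_0$ be a measure on $(0,\infty)$ of mass $m\in(0,\infty)$.
\begin{itemize}
\item[\rm(A)] If $M_2(0)<\infty$, there is a solution on $[0,1/(2M_2(0)))$, and any two solutions starting from $c_0$ coincide on their common interval.
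\item[\rm(B)] Without any assumption on $M_2(0)$, there is a solution on some interval $[0,\delta)$, $\delta>0$.
\end{itemize}
\end{theorem}

Together with Lemma~\ref{LM_reg}, part~(A) has the following consequence.

\begin{corollary}\label{CR_cont}
Every solution has a unique maximal extension. If this extension is defined on $[0,T)$ with $T<\infty$, then $M_2(t)\to\infty$ as $t\to T^-$.
\end{corollary}

For existence we adapt the Euler products of \cite[Section~3.3]{GHP}, with the vector field updated at each step. The uniqueness argument is a total variation estimate in the spirit of~\cite{Norris}.

\begin{proof}[\textbf{Proof of Theorem~\ref{TH_local}}]
\textsc{Existence in} (A). Let $g\in\Bm_m$ have measure~$\mu$, and let $\tau>0$. Write $g=g^\flat+g^\sharp$, where $g^\flat(z):=g(z+\tau)-g(\tau)$. The summands are Bernstein functions, with measures $e^{-\tau x}\mu$ and $(1-e^{-\tau x})\mu$. Define
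\[
S_\tau g(z):=g^\flat\big(z+\tau g(z)\big)+\int g^\sharp(\theta z)\,P(\di\theta).
\]
By Theorem~\ref{TH_BF}\,(A), $S_\tau g$ is a Bernstein function. Its limits at $0$ and $\infty$ are $0$ and $m$, so $S_\tau g\in\Bm_m$. If $\alpha:=g'(0^+)<\infty$, then $(S_\tau g)'(0^+)\le\alpha(1+\tau\alpha)$. Thus one step lowers $1/g'(0^+)$ by at most~$\tau$. Moreover,
\begin{multline}\label{EQ_increment}
\frac{S_\tau g(z)-g(z)}\tau=\big(1+g(z)\big)\int_0^1g'\big(z+u\tau(1+g(z))\big)\,\di u\\
-\int\!\!\int_0^1g'(\theta z+u\tau)\,\di u\,P(\di\theta).
\end{multline}

Let $g_0$ be the transform of $\mu_0$, $A:=2M_2(0)$, and $g^\tau(\cdot,t):=S_\tau^{\lfloor t/\tau\rfloor}g_0$. For $t\le1/A$ we have $0\le(g^\tau)'\le A$, and by~\eqref{EQ_increment},
\[
|g^\tau(z,t)-g^\tau(z,s)|\le\lambda A\,(|t-s|+\tau).
\]
Hence, along a sequence $\tau\to0$, $g^\tau$ converges locally uniformly on $[0,\infty)\times[0,1/A]$ to a continuous function $g\le\min\{m,Az\}$. By Theorem~\ref{TH_BF}\,(A), each $g(\cdot,t)$ is a Bernstein function and the $z$-derivatives converge. Summing~\eqref{EQ_increment} and using dominated convergence, we obtain \eqref{EQ_g} integrated in time. Integration in~$z$ gives~\eqref{EQ_U}. By Remark~\ref{RM_mass}, $g(\cdot,t)\in\Bm_m$, and Lemma~\ref{LM_transform} yields a solution.

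\medskip\noindent
\textsc{Uniqueness in} (A). Let $\mu_t$, $\tilde\mu_t$ come from two solutions with the same initial value. By Lemma~\ref{LM_reg}, on a given compact time interval their second moments $M_2$ are bounded by some~$A$. For a signed measure $\eta$, let $\|\eta\|$ be its total variation, and let $D\eta$ be the image of $\eta\otimes P$ under $(x,\theta)\mapsto\theta x$. Then \eqref{EQ_weak} says that
\[
\partial_t\mu_t+\lambda x\mu_t=(x\mu_t)*\mu_t+D(x\mu_t).
\]
Hence $\eta_t:=\mu_t-\tilde\mu_t$ equals $\int_0^te^{-\lambda x(t-r)}\Gamma_r\,\di r$, where
\[
\Gamma_r:=(x\eta_r)*\mu_r+(x\tilde\mu_r)*\eta_r+D(x\eta_r),\qquad
\|\Gamma_r\|\le\lambda\|x\eta_r\|+A\|\eta_r\|.
\]
The positive measures $\omega_t:=\int_0^te^{-\lambda x(t-r)}|\Gamma_r|\,\di r$ dominate $|\eta_t|$. By Tonelli's theorem,
\[
\|\omega_t\|+\lambda\int_0^t\|x\omega_r\|\,\di r=\int_0^t\|\Gamma_r\|\,\di r
\le\lambda\int_0^t\|x\omega_r\|\,\di r+A\int_0^t\|\omega_r\|\,\di r.
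\]
The middle term is finite, so the integral of $\|x\omega_r\|$ cancels. Gronwall's lemma gives $\omega_t=0$. This proves~(A), and hence Corollary~\ref{CR_cont}.

\medskip\noindent
\textsc{Proof of} (B). Let $\mu^n_0$ be the image of $\mu_0$ under $x\mapsto\min\{x,n\}$. Let $g^n$ correspond to the maximal solution starting from it, defined on $[0,T_n)$. Then $g^n(\cdot,0)\uparrow g_0$. Choose $L,\delta>0$ with $g_0(1/L+\lambda\delta)\le\kappa/8$. By~\eqref{EQ_transport}, $g^n(1/L,t)\le\kappa/8$ for $t<\min\{T_n,\delta\}$. Lemma~\ref{LM_reg} and Corollary~\ref{CR_cont} show that $T_n>\delta$ and that
\[
(g^n)'(z,t)\le A(t):=2Lm\sqrt{m/\kappa}+\frac{2m}{\kappa t},\qquad 0<t<\delta.
\]
Also $|\partial_tg^n|\le\lambda A(t)$. So a subsequence converges locally uniformly on $[0,\infty)\times(0,\delta)$ to a continuous family of Bernstein functions $g(\cdot,t)\le\min\{m,A(t)z\}$. By dominated convergence, $g$ satisfies~\eqref{EQ_U} for $s>0$, and by Remark~\ref{RM_mass}, $g(\infty,t)$ is constant on $(0,\delta)$.

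From~\eqref{EQ_modulus} we get $\sup_z|g(z,t)-g_0(z)|\le g_0(\lambda t)$, which tends to $0$ as $t\to0^+$. Hence this constant is~$m$, and $g$ is continuous at $t=0$ with $g(\cdot,0)=g_0$. Letting $s\to0^+$ in~\eqref{EQ_U}, with monotone convergence for the term containing~$B$, completes the proof.
\end{proof}

\subsection{The critical mass}\label{SS_critical}
\subsubsection{Statement of results}
For a solution on $[0,T)$, $T<\infty$, define the \textsl{escaping mass}
\[
\gamma:=\lim_{L\to\infty}\limsup_{t\to T^-}\mu_t\big((L,\infty)\big)=\lim_{z\to0^+}\limsup_{t\to T^-}g(z,t).
\]
The two limits agree because
\[
(1-e^{-zL})\,\mu_t\big((L,\infty)\big)\le g(z,t)\le\mu_t\big((L,\infty)\big)+mzL.
\]

\begin{theorem}\label{TH_main}
Let $B$ be any breakup law, and let $c_0$ be any measure on $(0,\infty)$ of mass $m\in(0,\infty)$.
\begin{itemize}
\item[\rm(A)] If $m\le m_*=2(N-1)$, there is a solution on $[0,\infty)$ starting from~$c_0$. In fact, every local solution extends to $[0,\infty)$.
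\item[\rm(B)] If $m>m_*$, every maximal solution starting from $c_0$ has a finite lifetime~$T$, and its escaping mass satisfies $m_*\le\gamma<m$. If $M_0(0)<\infty$, then $T\le2M_0(0)/\big(m(m-m_*)\big)$.
\end{itemize}
\end{theorem}

In view of Remark~\ref{RM_scaling}, this proves the conjecture.

\begin{corollary}\label{CR_VZ}
Equation~\eqref{EQ_VZ}, with an initial measure of mass $m\in(0,\infty)$, has a global mass-conserving weak solution if and only if $m\le1$.
\end{corollary}

The finiteness of $T$ in (B) is a localized form of the classical argument with the number of particles; for~\eqref{EQ_VZ} it is contained in~\cite{TV}. The main step for the rest of the theorem is the next proposition.

\subsubsection{Auxiliary statements and proofs}
\begin{proposition}\label{PR_quantum}
For every solution on a bounded interval $[0,T)$, we have $\gamma<m$, and either $\gamma=0$ or $\gamma\ge m_*$.
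\end{proposition}
\begin{proof}
Let $s\in[0,T)$ and $\zeta>0$. By~\eqref{EQ_transport}, $g(\zeta,t)\le g(\zeta+\lambda(T-s),s)$ for all $t\in[s,T)$. The upper limit of the left side as $t\to T^-$ is at least~$\gamma$. Since $\zeta$ is arbitrary,
\begin{equation}\label{EQ_cone}
g(z,s)\ge\gamma\qquad\text{whenever }z\ge\lambda(T-s).
\end{equation}
In particular, $\gamma\le g(\lambda T,0)<m$.

Suppose that $\gamma>0$. Fix $\theta_0\in(0,1)$ and $\varepsilon>0$, and put $N_0:=B\big([\theta_0,1)\big)$ and $h:=\theta_0/\lambda$. By the definition of~$\gamma$ we can choose $z>0$ so small that $s:=T-hz>0$ and
\[
g(\zeta,r)\le\gamma+\varepsilon\qquad\text{for all }\zeta\in(0,z],\ r\in[s,T).
\]
For $r\in[s,T)$ and $\theta\ge\theta_0$ we have $\theta z\ge\lambda(T-r)$, and so $g(\theta z,r)\ge\gamma$ by~\eqref{EQ_cone}. Thus \eqref{EQ_U} gives
\[
U(z,t)-U(z,s)\le(t-s)\Big[\frac{(\gamma+\varepsilon)^2}2+\gamma+\varepsilon-N_0\gamma\Big],\qquad s<t<T.
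\]
On the other hand, $U(z,s)\le(\gamma+\varepsilon)z$, while $U(z,t)\ge\gamma\big(z-\lambda(T-t)\big)$ by~\eqref{EQ_cone}. Let $t\to T^-$ and divide by~$z$:
\[
-\varepsilon\le h\Big[\frac{(\gamma+\varepsilon)^2}2+\gamma+\varepsilon-N_0\gamma\Big].
\]
Neither $h$ nor $N_0$ depends on~$\varepsilon$. Letting $\varepsilon\to0^+$, we obtain $\gamma\ge2(N_0-1)$. It remains to let $\theta_0\to0^+$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{TH_main}}]
Maximal solutions exist by Theorem~\ref{TH_local} and Corollary~\ref{CR_cont}. Suppose that one of them has a finite lifetime~$T$. If $\gamma=0$, then the hypothesis of Lemma~\ref{LM_reg} holds on some interval $[a,T)$. So $M_2$ is bounded near~$T$, contrary to Corollary~\ref{CR_cont}. By Proposition~\ref{PR_quantum}, it follows that $m_*\le\gamma<m$. This is impossible if $m\le m_*$, and (A) is proved.

Now let $m>m_*$, so that $N<\infty$. By~\eqref{EQ_U}, $\partial_tU$ is continuous and bounded. Since $g(\theta z,t)\le g(z,t)$, we have
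\[
\partial_tU\ge g\,(g-m_*)/2.
\]
Fix $\ell\in(m_*,m)$ and put $H(t):=\max_{z\ge0}\big(\ell z-U(z,t)\big)$. The maximum is positive, and it is attained at the point $z_t$ where $g(z_t,t)=\ell$. The function $H$ is Lipschitz, and $s\mapsto\ell z_t-U(z_t,s)$ touches it from below at $s=t$. Hence, for a.e.~$t$,
\[
\frac{\di H}{\di t}=-(\partial_tU)(z_t,t)\le-\frac{\ell(\ell-m_*)}2.
\]
Therefore $T\le2H(0)/\big(\ell(\ell-m_*)\big)<\infty$. Finally, $H(0)\le\sup_z\big(mz-U(z,0)\big)=M_0(0)$, and we may let $\ell\to m$.
\end{proof}

\subsection{Self-similar and stationary solutions}\label{SS_profiles}
A family $(c_t)_{t>0}$ is a \textsl{self-similar solution} if it is a solution on $[s,\infty)$ for every $s>0$, and $\mu_t$ is the image of $\mu_1$ under $x\mapsto x/t$. Equivalently, $g(z,t)=\Phi(z/t)$ for some \textsl{profile} $\Phi\in\Bm_m$.

\begin{theorem}\label{TH_profiles}
Let $N<\infty$ and $m>0$. A self-similar solution of mass $m$ exists if and only if $m<m_*$. A stationary solution of mass $m$ exists if and only if $m=m_*$.
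\end{theorem}
\begin{proof}
For $\sigma\ge0$ consider the equation
\begin{equation}\label{EQ_profile}
\frac{\Psi(\xi)^2}2+\Psi(\xi)+\sigma\int_0^\xi\zeta\Psi'(\zeta)\,\di\zeta=\int\Psi(\theta\xi)\,B(\di\theta),\qquad\xi>0.
\end{equation}
By Lemma~\ref{LM_transform}, its solutions in $\Bm_m$ give exactly the stationary solutions when $\sigma=0$, and exactly the profiles when $\sigma=1$. If $\Psi$ solves it with some $\sigma>0$, then $\xi\mapsto\Psi(\xi/\sigma)$ solves it with $\sigma=1$. Letting $\xi\to\infty$, we see that a solution $\Psi\in\Bm_m$ satisfies
\begin{equation}\label{EQ_number}
\sigma\int_0^\infty\zeta\Psi'(\zeta)\,\di\zeta=\frac{m(m_*-m)}2,
\end{equation}
where the left side is read as $0$ if $\sigma=0$. This proves that both conditions are necessary.

To prove existence, put
\[
d(h_1,h_2):=\sup_{\xi>0}\ \xi^{-1}e^{-2\xi/\kappa}\,|h_1(\xi)-h_2(\xi)|.
\]
Let $\mathcal H$ be the set of completely monotone $h$ with $d(h,1)<\infty$. For such $h$ we have $h(0^+)=1$ and $0<h\le1$. By Theorem~\ref{TH_BF}\,(B), the metric space $(\mathcal H,d)$ is complete, and the function
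\[
\mathcal T_\sigma h(\xi):=\Big(1+\sigma\xi+\int_0^\xi h(\zeta)\,\di\zeta\Big)^{-1}\int h(\theta\xi)\,P(\di\theta)
\]
is completely monotone. Since $0\le1-\mathcal T_\sigma1(\xi)\le(1+\sigma)\xi$, we have $\mathcal T_\sigma1\in\mathcal H$. Moreover,
\begin{align*}
|\mathcal T_\sigma h_1(\xi)-\mathcal T_\sigma h_2(\xi)|
&\le\int|h_1-h_2|(\theta\xi)\,P(\di\theta)+\int_0^\xi|h_1-h_2|\,\di\zeta\\
&\le\Big(1-\kappa+\frac\kappa2\Big)\,\xi e^{2\xi/\kappa}\,d(h_1,h_2).
\end{align*}
So $\mathcal T_\sigma$ is a contraction of~$\mathcal H$. As $d(\mathcal T_\sigma h,\mathcal T_{\tilde\sigma}h)\le|\sigma-\tilde\sigma|$, its fixed point $h_\sigma$ depends continuously on $\sigma\in[0,\infty)$.

The Bernstein function $\Psi_\sigma(\xi):=\int_0^\xi h_\sigma(\zeta)\,\di\zeta$ satisfies
\[
(1+\sigma\xi+\Psi_\sigma)\Psi_\sigma'=\int\Psi_\sigma'(\theta\xi)\,P(\di\theta),
\]
and integration gives~\eqref{EQ_profile}. The right side of \eqref{EQ_profile} is at most $N\Psi_\sigma(\xi)$, so $\Psi_\sigma\le m_*$. Hence $\Psi_\sigma\in\Bm_{m(\sigma)}$ for some $m(\sigma)\in(0,m_*]$. By~\eqref{EQ_number}, $m(0)=m_*$, which gives the stationary solution. For $\sigma>0$, \eqref{EQ_number} also yields
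\begin{equation}\label{EQ_tail}
0\le m(\sigma)-\Psi_\sigma(\xi)\le\frac{m(\sigma)\,m_*}{2\sigma\xi}.
\end{equation}
It follows that $m(\sigma)$ is continuous on $(0,\infty)$. It is continuous at $0$ as well, because $m(\sigma)=\sup_\xi\Psi_\sigma(\xi)$ is lower semicontinuous and has its maximum there. Taking $\xi=m_*/\sigma$ in~\eqref{EQ_tail} and using $\Psi_\sigma(\xi)\le\xi$, we get $m(\sigma)\le2m_*/\sigma$. Thus $m(\sigma)$ takes every value in $(0,m_*)$ at some $\sigma>0$.
\end{proof}

\subsection{Convergence to self-similarity}\label{SS_conv}
In this section we assume that
\begin{equation}\label{EQ_mono}
N<\infty\quad\text{and}\quad P(\di\theta)=p(\theta)\,\di\theta\ \text{ with $p$ bounded and non-decreasing.}
\end{equation}
This holds for the power laws of Remark~\ref{RM_scaling} with $\nu>-1$, in particular for the breakup law of~\eqref{EQ_VZ}.

\begin{theorem}\label{TH_conv}
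Under assumption~\eqref{EQ_mono}, the following statements hold.
\begin{itemize}
\item[\rm(A)] Any two solutions with the same initial measure coincide on their common interval.
\item[\rm(B)] For each $m\in(0,m_*)$ there is exactly one profile $\Phi\in\Bm_m$. For every global solution of mass~$m$, the image of $\mu_t$ under $x\mapsto tx$ converges weakly, as $t\to\infty$, to the measure of~$\Phi$.
\item[\rm(C)] If in {\rm(B)} the initial number of particles $M_0(0)$ is finite, then
\[
\int_0^\infty|g(t\xi,t)-\Phi(\xi)|\,\di\xi\le\frac{M_0(0)}t,\qquad t>0.
\]
\end{itemize}
\end{theorem}

All three statements follow from a local $L^1$ contraction, of the kind introduced by Kru\v{z}kov~\cite{Kruzkov} for conservation laws.

\begin{lemma}\label{LM_L1}
Assume~\eqref{EQ_mono}, and let $g_1$, $g_2$ correspond to solutions of mass~$m$ on $[0,T)$. Put $w:=|g_1-g_2|$. Then for $0<s<t<T$ and $R>0$,
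\begin{equation}\label{EQ_L1}
\int_0^Rw(z,t)\,\di z\le\int_0^{R+\lambda(t-s)}w(z,s)\,\di z.
\end{equation}
\end{lemma}
\begin{proof}
Since $\int_0^1\theta^{-1}p(\theta)\,\di\theta=N<\infty$, we have $p(0^+)=0$. So $p(\theta)=\rho\big((0,\theta]\big)$ a.e., for a finite positive measure $\rho$ on $(0,1)$. By Fubini's theorem, \eqref{EQ_g} takes the form
\[
\partial_tg=\Big(g+\frac{g^2}2\Big)'-\frac1z\int\big(g(z,t)-g(uz,t)\big)\,\rho(\di u).
\]
By Lemma~\ref{LM_reg}, $w$ is Lipschitz on $[0,\infty)\times[s,t]$, and it vanishes at $z=0$. Put $\beta:=1+(g_1+g_2)/2\le\lambda$. Subtracting the equations and multiplying by the sign of $g_1-g_2$, we get, almost everywhere,
\[
\partial_rw(z,r)\le(\beta w)'(z,r)-\frac1z\int\big(w(z,r)-w(uz,r)\big)\,\rho(\di u).
\]
With $Z:=R+\lambda(t-r)$ it follows that, for a.e. $r\in[s,t]$,
\[
\frac{\di}{\di r}\int_0^Zw(z,r)\,\di z\le\big(\beta(Z,r)-\lambda\big)\,w(Z,r)-\int\!\!\int_{uZ}^Z\frac{w(z,r)}z\,\di z\,\rho(\di u)\le0.\qedhere
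\]
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{TH_conv}}]
Statement (A) follows by letting $s\to0^+$ in~\eqref{EQ_L1}.

Let $m<m_*$. A profile $\Phi\in\Bm_m$ exists by Theorem~\ref{TH_profiles}, and $\Phi(z/s)\to m$ as $s\to0^+$ for every $z>0$. Apply \eqref{EQ_L1} to two self-similar solutions of mass~$m$, with the time origin moved to~$s/2$. As $s\to0^+$ the right side tends to~$0$, so the profile is unique.

In the same way, apply \eqref{EQ_L1} to $g$ and $\Phi(z/t)$, with $Rt$ in place of~$R$. Letting $s\to0^+$, we obtain
\[
\int_0^R|g(t\xi,t)-\Phi(\xi)|\,\di\xi\le\frac1t\int_0^{(R+\lambda)t}\big(m-g(z,0)\big)\,\di z.
\]
The right side tends to $0$ as $t\to\infty$, because $g(\infty,0)=m$. The functions $\xi\mapsto g(t\xi,t)$ are monotone and $\Phi$ is continuous, so the convergence is pointwise. These functions are the transforms of the rescaled measures, and Theorem~\ref{TH_BF}\,(C) gives~(B). Finally, $\int_0^\infty\big(m-g(z,0)\big)\,\di z=M_0(0)$, which gives~(C).
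\end{proof}

\end{document}
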